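\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\title{Sum-of-Squares Integrality Gaps and\\ the Log-Density Threshold at Every Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chlamt\'a\v{c} and Manurangsi showed that, in a random hypergraph, $\tilde\Omega(\log n)$ rounds of Sherali-Adams cannot rule out a $k$-vertex subhypergraph just below the log-density threshold. We replace Sherali-Adams by Sum-of-Squares and find the exact exponent of the number of levels.

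Let the random hypergraph have average degree $\Delta_G$, and let $r=n^\delta$ and $k\le\sqrt{nr}$. Until it meets the true optimum, the threshold at which level $r$ rules out a nearly $\Delta$-regular subhypergraph on $k$ vertices is $\log_{k/r}\Delta=\log_{n/r}\Delta_G$. The lower bound holds with a lifted objective function. For graphs we find the threshold for every $k$. This gives an integrality gap of $(n/r)^{1/4-\varepsilon}$ for Densest $k$-Subgraph at every level $r=n^\delta$, and the same gap for every semidefinite relaxation of size $\exp(r)$. For Sherali-Adams we obtain polynomially many rounds for all $k$. Our main tool shows that constant noise makes a pseudo-calibrated moment matrix positive semidefinite up to a nearly exponentially small error.
\end{abstract}

\section{Introduction}

The log-density framework~\cite{BCCFV10} predicts the approximability of a problem by asking when a random instance can be told apart from one with a planted solution. Its predictions agree with the best known ratios for Densest $k$-Subgraph (D$k$S)~\cite{BCCFV10}, Smallest $p$-Edge Subgraph (S$p$ES)~\cite{CDK12} and Small Set Bipartite Vertex Expansion (SSBVE)~\cite{CDM17}.

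In D$k$S, and in its hypergraph version D$k$SH, we seek $k$ vertices that span as many edges as possible. A relaxation detects a planted solution by solving the following problem.

\begin{definition}[Dense Subhypergraph Refutation]
Given a random $c$-uniform hypergraph $G\sim\cG_c(n,n^{-\alpha})$, certify that no subhypergraph has at most $k$ vertices, maximum degree at most $\Delta$, and $\Omega(k\Delta)$ hyperedges.
\end{definition}

The degrees of $G$ are of order $\Delta_G=n^{c-1-\alpha}$, and the log-density threshold is $\log_k\Delta=\log_n\Delta_G$. The Planted Dense Subgraph Conjecture (see~\cite{CM18}) says that, for graphs and $k\le\sqrt n$, a planted subgraph below this threshold cannot be detected in polynomial time.

Chlamt\'a\v{c} and Manurangsi~\cite{CM18} proved that $\tilde\Omega(\log n)$ rounds of Sherali-Adams fail below the threshold, and asked about Sum-of-Squares (SoS). Jones, Potechin, Rajendran and Xu~\cite{JPRX23} answered this for graphs and $k\le\sqrt n$, at degree $n^\delta$ for some small $\delta>0$. We ask how many levels are really needed, for both graphs and hypergraphs.

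\subsection{Our Results}

Throughout, the uniformity $c\ge2$ and all exponents are constants. The answer is that $r$ levels have the effect of dividing both $n$ and $k$ by $r$.

\begin{theorem}[informal; see Theorem~\ref{thm:main}]\label{thm:informal}
Let $k=n^\beta$ and $r=n^\delta$, where $0<\delta<\min\{\beta,\alpha/(c-1)\}$ and $k\le\sqrt{nr}$. Level $r$ of SoS solves the refutation problem if
\[
\frac{\log\Delta}{\log(k/r)}>\frac{\log\Delta_G}{\log(n/r)}.
\]
It fails if the inequality is reversed, even when all constraints and the objective are lifted. For graphs with $k>\sqrt{nr}$, the threshold is $\Delta=\max\{\sqrt{\Delta_G},\,k\Delta_G/n\}$.
\end{theorem}

At the upper end of the range of $\delta$, the threshold meets the true optimum. The theorem therefore settles every level for all graphs, and for hypergraphs with $k\le\sqrt n$. For example, in the challenge problem of~\cite{BCCFV10} we have $\Delta_G=k=\sqrt n$ and $\Delta=n^{1/4-\varepsilon}$, and the required level is $n^{4\varepsilon/(1+4\varepsilon)\pm o(1)}$.

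We obtain the following gaps, all with lifted objectives. Minimum $p$-Union (M$p$U) asks for a given number of hyperedges covering as few vertices as possible, and S$p$ES is its graph case. SSBVE is the same problem on a bipartite incidence graph with left side $L$.

\begin{corollary}\label{cor:gaps}
For all $\delta\in(0,1)$ and $\varepsilon>0$, level $n^\delta$ of SoS has integrality gap at least
\begin{enumerate}
\item $n^{(1-\delta)(c-1)/4-\varepsilon}$ for D$k$SH, and so $n^{(1-\delta)/4-\varepsilon}$ for D$k$S;
\item $n^{(1-\delta)(\sqrt c-1)/(\sqrt c+1)-\varepsilon}$ for M$p$U, and so $n^{(1-\delta)(3-2\sqrt2)-\varepsilon}$ for S$p$ES.
\end{enumerate}
For SSBVE, level $|L|^\delta$ has gap at least $|L|^{(1-\delta)/4-\varepsilon}$.
\end{corollary}

The lower bound extends beyond hierarchies.

\begin{corollary}\label{cor:sdp}
Every semidefinite relaxation of D$k$SH of size at most $\exp(n^\delta)$, with a feasible region independent of the input, has integrality gap at least $n^{(1-\delta)(c-1)/4-\varepsilon}$.
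\end{corollary}

For graphs with $k>\sqrt n$, SoS beats the log-density threshold, whereas the Sherali-Adams bound of~\cite{CM18} holds for all $k$. For constant $c$ we improve that bound over its whole range.

\begin{theorem}[informal; see Theorem~\ref{thm:sa}]
For every $k=n^\beta$ and every small $\delta>0$, there is a Sherali-Adams solution with $r=n^\delta$ rounds for a subhypergraph with at most $k$ vertices and at least $k^{c-\alpha}/r^{8c}$ hyperedges. The size, density and minimum degree constraints are all lifted.
\end{theorem}

\subsection{Related Work}

The closest result is that of Jones et al.~\cite{JPRX23}. Their theorem leaves the exponent of the degree unspecified and controls the numbers of vertices and edges in pseudo-expectation. Theorem~\ref{thm:informal} gives the optimal exponent, lifts both bounds, and covers hypergraphs and larger $k$. Earlier SoS gaps came from reductions and have smaller exponents~\cite{BCVGZ12,CMMV17}.

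Dhawan, Mao and Wein~\cite{DMW23} found the detection threshold for polynomials of degree $n^{o(1)}$. We use their idea of conditioning the planted part to be locally sparse.

On the algorithmic side, counting trees with pinned leaves and trading subexponential time for approximation both go back to~\cite{BCCFV10}. Our threshold is also the one at which a dense subhypergraph must contain an unusually dense part on about $r$ vertices, by results of Janzer, Sudakov and Tomon~\cite{JST24} and of Kuang and Wang~\cite{KW26}. Our upper bound adds a certificate within SoS.

Pseudo-calibration is due to Barak et al.~\cite{BHKKMP16}, and its general relation to low-degree tests was studied in~\cite{HKPRSS17}. Lee, Raghavendra and Steurer~\cite{LRS15} introduced the approximation of positive semidefinite (PSD) matrix functions by low-degree squares. Exponential lower bounds on semidefinite relaxations have recently appeared for matching~\cite{OAI26} and for CSPs~\cite{KL26}. Theorem~\ref{thm:pos} belongs to this line of work, and we claim no priority for the general principle. We prove the version that we need, which is uniform in the edge probability and has a nearly linear exponent.

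\subsection{Our Technique}

A pseudo-calibrated moment matrix is the low-degree part of a PSD matrix function of $G$. It therefore correlates nonnegatively with every low-degree square. We apply noise to $G$ and follow the negative eigenvalues. If they vary rapidly with $G$, noise shrinks them quickly. If they vary slowly, they define a test that becomes mostly a low-degree square after noise, so they must already be tiny. Positivity thus reduces to a second moment estimate, and no decomposition into graph matrices is needed.

To satisfy the constraints exactly, we perturb the planted solution so that each matrix has enough slack to absorb the error. For the matching refutation, we count a tree for which Jensen's inequality has an SoS proof, and bound a high moment of the count.

\subsection{Organization}

Section~\ref{sec:solution} states the main theorem and proves the lower bound, using a positivity theorem proved in Section~\ref{sec:pos}. Section~\ref{sec:upper} gives the refutation, and Section~\ref{sec:sa} treats Sherali-Adams. The corollaries are derived in Section~\ref{sec:gaps}, and Section~\ref{sec:open} lists what remains open.

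\section{Our Sum-of-Squares Solution and Its Properties}\label{sec:solution}

Fix $0<\alpha<c-1$, $0<\beta<1$ and $\delta,\sigma>0$. Let $G=(V,E)\sim\cG_c(n,p)$, and write
\[
p=n^{-\alpha},\quad a=c-1-\alpha,\quad k=\lfloor n^\beta\rfloor,\quad r=\lceil n^\delta\rceil,\quad \Delta=\lceil n^\sigma\rceil,\quad \theta(\delta)=a\,\frac{\beta-\delta}{1-\delta}.
\]

A \emph{configuration} is a set $\omega\subseteq V\cup\binom Vc$ that contains the vertices of each of its hyperedges. The variables $x_v$ and $z_e$ indicate $v\in\omega$ and $e\in\omega$, and $x_S=\prod_{v\in S}x_v$. Polynomials are taken modulo $x_v^2=x_v$, $z_e^2=z_e$, and $z_ex_v=z_e$ for $v\in e$.

A \emph{level-$r$ pseudo-expectation} is a linear functional $\pE$ on polynomials of degree at most $2r+1$, with $\pE[1]=1$ and $\pE[g^2]\ge0$ whenever $\deg g\le r$. It \emph{satisfies} a linear constraint $\ell\ge0$ if $\pE[\ell g^2]\ge0$ for all such $g$. Our size, degree and density constraints are
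\begin{align}
k-\textstyle\sum_{v\in V}x_v&\ge0,\label{eq:size}\\
\Delta-\textstyle\sum_{e\ni v}z_e&\ge0\qquad(v\in V),\label{eq:deg}\\
\textstyle\sum_{e\in E}z_e-m&\ge0.\label{eq:dens}
\end{align}
A configuration is \emph{feasible} if it obeys \eqref{eq:size} and \eqref{eq:deg}. This does not depend on $G$.

\begin{theorem}\label{thm:main}
Let $\delta<\min\{\beta,\alpha/(c-1)\}$. The following hold with high probability (w.h.p.).
\begin{enumerate}
\item[(a)] If $\beta\le(1+\delta)/2$ and $\sigma<\theta(\delta)$, some level-$r$ pseudo-expectation satisfies \eqref{eq:size}--\eqref{eq:dens} with $m=\Omega(k\Delta)$.
\item[(b)] If $\sigma>\theta(\delta)$, every level-$r$ pseudo-expectation satisfying \eqref{eq:size} and \eqref{eq:deg} has $\pE\sum_{e\in E}z_e\le n^{-\Omega(1)}k\Delta$.
\item[(c)] If $c=2$ and $\beta>(1+\delta)/2$, the conclusion of (a) holds for $\sigma<\max\{a/2,\beta-\alpha\}$, and that of (b) holds for $\sigma>\max\{a/2,\beta-\alpha\}$.
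\end{enumerate}
\end{theorem}

The polynomials $x_S\prod_{v\in T}(1-x_v)$ and $x_e-z_e$ are idempotent, and hence squares. So in (a), the values $y_S=\pE[x_S]$ satisfy $r-c$ rounds of the lifted size and density constraints of~\cite{CM18}.

The rest of this section proves (a).

\paragraph{Notation.}
We view $G$ as a $p$-biased bit vector $(G_e)$. Its orthonormal characters are $\chi_F=\prod_{e\in F}\chi_e$, where $\chi_e=(G_e-p)/\sqrt{p(1-p)}$. For a matrix-valued $f=\sum_F\hat f(F)\chi_F$, let $f^{\le D}$ be the part with $|F|\le D$, and define $f^{=D}$ and $f^{>D}$ likewise. Let $\langle f,g\rangle=\Ex\tr(f^\top g)$, and let $\|f\|_q$ be the $L^q$ norm of the Frobenius norm of $f$.

The noise operator $P_t$ multiplies $\chi_F$ by $\ee^{-t|F|}$. Equivalently, it resamples each bit with probability $1-\ee^{-t}$. A symmetric matrix $B$ has positive and negative parts $B_\pm\succeq0$, with $B=B_+-B_-$.

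\begin{theorem}\label{thm:pos}
There are absolute constants $T_*,c_*>0$ with the following property. Let $A$ be a function from any finite $p$-biased cube to the $M\times M$ PSD matrices. For all integers $D\ge4$ and all $t\ge T_*$,
\[
\Ex\tr\big(P_tA^{\le2D}\big)_-\le 3M\,\|A^{\le2D}\|_2\,\exp(-c_*D/\log^2D).
\]
\end{theorem}

\paragraph{Parameter Selection.}
\begin{itemize}
\item Since $\sigma<\theta(\delta)$, we can fix $\delta<\delta'<\min\{\beta,\alpha/(c-1)\}$ and $\lambda$ with
\begin{equation}\label{eq:lambda}
\frac{\sigma}{\beta-\delta'}<\lambda<\frac{a}{1-\delta'}.
\end{equation}
Put $\gamma=c-1-\lambda$, which lies in $(0,c-1)$.
\item $D=\lceil n^{\delta'}\rceil$, $T=T_*+\ln4$ and $\rho=\ee^{-T}$.
\item $k_0=\lfloor k/2\rfloor$, $q=\Delta/(2k^{c-1})$, $m_0=\frac q2\binom{k_0}c$ and $m=\rho m_0/2^{c+4}=\Theta(k\Delta)$.
\end{itemize}
A quantity is \emph{negligible} if it is at most $\exp(-\Omega(D/\log^2D))$. It stays negligible when multiplied by $n^{O(r)}$.

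\paragraph{The Solution.}
A hypergraph is \emph{$(j_0,\gamma)$-sparse} if any $j\le j_0$ of its hyperedges span at least $\gamma j$ vertices. Let $\cS$ be the set of feasible configurations with at most $(c+1)r$ elements, so $|\cS|=n^{O(r)}$. Sample the following \emph{hidden variables}, independently of $G$.
\begin{enumerate}
\item Choose a uniform $k_0$-set $X\subseteq V$. Choose $H\sim\cG_c(X,q)$, conditioned on being $(3D,\gamma)$-sparse, having all degrees below $\Delta$, and having at least $m_0$ hyperedges.
\item Choose $\xi\in\cS$ uniformly. Choose $\tau$ uniformly from $(c+1)r+1$ equally spaced points running from $1/2$ to $1$.
\item Put each vertex of $X\setminus\xi$ into a set $U$ independently with probability $\tau$. Let $\omega=\xi\cup U\cup H[U]$.
\end{enumerate}
The configuration $\omega$ is always feasible.

Let $\mu=(1/2-p)/\sqrt{p(1-p)}$. Put $L_e=1+\mu\chi_e$ for $e\in H$, and $L_e=1$ otherwise. Then $L_H=\prod_eL_e$ is the density of the distribution in which hyperedges of $H$ have probability $1/2$ and all others have probability $p$. For a function $\phi$ of the hidden variables, define
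\[
\Lambda[\phi]=\Ex_{\rm hid}\big[\phi\cdot P_TL_H^{\le2D}(G)\big].
\]
Our solution is $\pE[g]=\Lambda[g(\omega)]/\Lambda[1]$.

\subsection{Local Sparsity and the Low-Degree Norm}

\begin{lemma}\label{lem:sparse}
On $N$ vertices, at most $(Cj^{c-1})^j(N/j)^v$ sets of $j$ hyperedges span exactly $v$ vertices, where $C=\ee^2c^c$. Consequently, for any $0<\gamma<c-1$, $j_0\le N$ and $q$ with $N^{c-1}q(j_0/N)^{c-1-\gamma}\to0$, the hypergraph $\cG_c(N,q)$ is w.h.p.\ $(j_0,\gamma)$-sparse.
\end{lemma}

\begin{proof}
The count is at most $(\ee N/v)^v(\ee v^c/j)^j$. The first claim follows from $v\le cj$ and $(\ee j/v)^v\le\ee^j$. Summing over $v<\gamma j$, sparsity fails with probability at most
\[
\sum_{j\le j_0}cj\,\big(CN^{c-1}q(j/N)^{c-1-\gamma}\big)^j=o(1).\qedhere
\]
\end{proof}

By \eqref{eq:lambda}, we have $\Delta(D/k)^\lambda\to0$. Lemma~\ref{lem:sparse} and the Chernoff bound then show that the event conditioned on in step 1 has probability $1-o(1)$. Let $\bar L=\Ex_{\rm hid}L_H$.

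\begin{lemma}\label{lem:norm}
$\|\bar L^{\le3D}\|_2\le n^{O(r)}$.
\end{lemma}

\begin{proof}
Let $F$ have $j\le3D$ hyperedges and span $v$ vertices. Its coefficient in $\bar L$ is $\mu^j\Pr[F\subseteq H]$. This is at most $2p^{-j/2}(k/n)^vq^j$, and is zero if $v<\gamma j$. Hence, for $j\ge1$,
\[
\|\bar L^{=j}\|_2^2\le4\sum_{\gamma j\le v\le cj}\Big(\frac{Cj^{c-1}q^2}{p}\Big)^j\Big(\frac{k^2}{nj}\Big)^v.
\]
For $j\le r$ this is $n^{O(r)}$. For $j>r$ we have $k^2\le nj$, so it is at most $4cj(CQ_j)^j$, where
\[
Q_j=\frac{j^{c-1}q^2}{p}\Big(\frac{k^2}{nj}\Big)^\gamma=\frac{\big(k^{c-1}q\,(j/k)^\lambda\big)^2}{n^a(j/n)^\lambda}.
\]
Now $Q_j$ increases with $j$. At $j=3D$, the numerator tends to $0$ and the denominator to $\infty$, by \eqref{eq:lambda}. The levels above $r$ therefore contribute $o(1)$.
\end{proof}

\begin{corollary}\label{cor:fixed}
Let $\phi$ be a PSD matrix function of the hidden variables, with dimension and entries bounded by $n^{O(r)}$. Then $\Ex_G\tr\Lambda[\phi]_-$ is negligible.
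\end{corollary}

\begin{proof}
The function $A=\Ex_{\rm hid}[\phi L_H]$ is PSD. All coefficients of $L_H$ are nonnegative, so $\|A^{\le2D}\|_2\le n^{O(r)}\|\bar L^{\le2D}\|_2$. Apply Lemma~\ref{lem:norm} and Theorem~\ref{thm:pos}.
\end{proof}

By Markov's inequality, polynomially many such traces are w.h.p.\ all negligible.

\subsection{The Normalization}

We use the reverse hypercontractive inequality of Mossel, Oleszkiewicz and Sen~\cite{MOS13}, with exponents $1/2$ and $-1$. On any finite product space, every nonzero $u\ge0$ satisfies
\[
\Ex[1/P_{\ln4}u]\le(\Ex\sqrt u)^{-2}.
\]

\begin{lemma}\label{lem:normal}
W.h.p., $\Lambda[1]\ge n^{-O(r)}$.
\end{lemma}

\begin{proof}
Let $f=P_{T_*}\bar L^{\le2D}$. Then $\Ex f=1$ and $\|f\|_2\le n^{O(r)}$. H\"older's inequality gives $1\le\Ex f_+\le(\Ex\sqrt{f_+})^{2/3}\|f\|_2^{2/3}$. Thus $\Ex[1/P_{\ln4}f_+]\le\|f\|_2^2$, and w.h.p.\ $P_{\ln4}f_+\ge n^{-O(r)}$.

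By Theorem~\ref{thm:pos}, $P_{\ln4}f_-$ has negligible mean, so it is w.h.p.\ negligible. Finally, $\Lambda[1]=P_{\ln4}f_+-P_{\ln4}f_-$.
\end{proof}

\subsection{Proof of Positivity and the Size and Degree Constraints}

Let $\ell$ be the constant $1$ or a left-hand side of \eqref{eq:size} or \eqref{eq:deg}. Put $\cS_\ell=\{\zeta\in\cS:\ell(\zeta)>0\}$, and let $b_\ell(\omega)$ be the vector $(\ind[\zeta\subseteq\omega])_{\zeta\in\cS_\ell}$.

On feasible configurations, a polynomial $g$ of degree at most $r$ is a combination of the indicators $\ind[\zeta\subseteq\omega]$ with $\zeta\in\cS$. Those with $\ell(\zeta)=0$ vanish wherever $\ell(\omega)>0$. So $\Lambda[\ell g^2]$ is a value of the quadratic form of $\Lambda[\ell b_\ell b_\ell^\top]$.

\begin{lemma}\label{lem:slack}
For some $\eta=n^{-O(r)}$ and all $X,H,\ell$, we have $\Ex[\ell b_\ell b_\ell^\top\mid X,H]\succeq\eta I$.
\end{lemma}

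\begin{proof}
Let $g=\sum_{\zeta\in\cS_\ell}g_\zeta\ind[\zeta\subseteq\omega]$, and fix $\xi\in\cS_\ell$. Given this $\xi$, we always have $\ell(\omega)\ge1$. Indeed, $\omega$ has fewer than $k$ vertices, the vertices of $\xi$ keep their degrees, and all other degrees are below $\Delta$.

The mean of $g(\omega)$ given $X,H,\xi,\tau$ is a polynomial in $\tau$ of degree at most $(c+1)r$. Its value at $\tau=0$ is $g(\xi)$. Lagrange interpolation from our points has coefficients bounded by $n^{O(r)}$. By Cauchy--Schwarz,
\[
g(\xi)^2\le n^{O(r)}\,\Ex[\ell g^2\mid X,H,\xi]\le n^{O(r)}\,\Ex[\ell g^2\mid X,H].
\]
Inclusion-exclusion gives $g_\zeta=\sum_J(-1)^{|J|}g(\zeta\setminus J)$, where $J$ ranges over the sets consisting of hyperedges and isolated vertices of $\zeta$. Each $\zeta\setminus J$ lies in $\cS_\ell$. Hence $\sum_\zeta g_\zeta^2\le n^{O(r)}\Ex[\ell g^2\mid X,H]$.
\end{proof}

Since $L_H$ depends only on $H$, conditioning $\phi$ on $X,H$ does not change $\Lambda[\phi]$. Apply Corollary~\ref{cor:fixed} to $\Ex[\ell b_\ell b_\ell^\top\mid X,H]-\eta I$ and use Lemma~\ref{lem:normal}. W.h.p., for all $n+2$ choices of $\ell$,
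\begin{equation}\label{eq:slack}
\Lambda[\ell b_\ell b_\ell^\top]\succeq n^{-O(r)}I.
\end{equation}
Thus $\pE$ is a level-$r$ pseudo-expectation satisfying \eqref{eq:size} and \eqref{eq:deg}.

\subsection{Proof of the Density Constraint}

This constraint involves $G$, so we must move it through the noise operator. Let $\phi=b_1b_1^\top$ and
\[
Z=\sum_eG_e\,\Lambda[z_e\phi]-2m\,\Lambda[\phi].
\]

\begin{lemma}\label{lem:density}
$\Ex_G\tr Z_-$ is negligible.
\end{lemma}

\begin{proof}
Let $\pi_e=p+\rho(1/2-p)$ for $e\in H$, and $\pi_e=p$ otherwise. Then $G_eP_TL_e=\pi_eG_e/p$. Define
\[
\tilde G_e=\frac{\pi_e}{L_e}\Big(1+\frac{G_e/p-1}{\rho}\Big),\qquad\text{so that}\qquad G_e\,P_TL_H=P_T(\tilde G_eL_H).
\]
Put $Y=\sum_ez_e\tilde G_e-2m$, $A=\Ex_{\rm hid}[\phi YL_H]$ and $A'=\Ex_{\rm hid}[\phi Y_+L_H]$. The function $A'$ is PSD. We compare it with $Z$ in three steps.

\emph{Step 1: $\|(A'-A)^{\le2D}\|_2$ is negligible.}
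Fix $X,H,\xi,\tau$. The vertices of $\xi$ meet $o(m_0)$ hyperedges of $H$, so $|H[U]|$ has mean at least $(1-o(1))m_0/2^c$. Each vertex changes it by at most $\Delta$. By the bounded differences inequality, $|H[U]|\ge m_0/2^{c+1}$ except with probability $\ee^{-\Omega(k)}$.

Now draw $G$ with density $L_H$. The $\tilde G_e$ are independent, have means $\pi_e$, and satisfy $|\tilde G_e|\le1/\rho$. Since $\pi_e\ge\rho/2$ on $H$, the sum $\sum_ez_e\tilde G_e$ has mean at least $4m$ on the event above. It has at most $k\Delta$ terms, so Hoeffding's inequality gives $\Pr[Y<0]\le\ee^{-\Omega(k)}$ overall. Hence $\|A'-A\|_1\le n^{O(r)}\ee^{-\Omega(k)}$.

There are $n^{O(D)}$ characters of degree at most $2D$, each bounded by $n^{O(D)}$. As $D\log n=o(k)$, the claim follows.

\emph{Step 2: $\|A^{\le2D}\|_2\le n^{O(r)}$.}
Both coefficients of $\tilde G_eL_e$ are bounded by $n^{O(1)}$. So the coefficient of $\tilde G_eL_H$ at $F$ has absolute value at most $n^{O(1)}\hat L_H(F\setminus\{e\})$. Average over the hidden variables, apply Lemma~\ref{lem:norm}, and sum over $e$.

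\emph{Step 3: $\|P_TA^{\le2D}-Z\|_2$ is negligible.}
Let $K_e=P_T\Ex_{\rm hid}[z_e\phi L_H]$. Multiplication by $G_e$ changes degrees by at most one, so
\begin{align*}
P_TA^{\le2D}-Z&=\sum_e\big((G_eK_e)^{\le2D}-G_eK_e^{\le2D}\big)\\
&=\sum_e\big((G_eK_e^{=2D+1})^{\le2D}-(G_eK_e^{=2D})^{>2D}\big).
\end{align*}
By Lemma~\ref{lem:norm}, this has norm at most $\rho^{2D}n^{O(r)}$.

By Steps 1 and 2, Theorem~\ref{thm:pos} shows that $\Ex\tr\big(P_T(A')^{\le2D}\big)_-$ is negligible. Steps 1 and 3 transfer this to $Z$, because $\tr(\cdot)_-$ is $\sqrt{|\cS|}$-Lipschitz in the Frobenius norm.
\end{proof}

The matrix of the lifted constraint \eqref{eq:dens} is $(Z+m\Lambda[\phi])/\Lambda[1]$. It is w.h.p.\ PSD, by Lemma~\ref{lem:density} and \eqref{eq:slack} with $\ell=1$. This proves Theorem~\ref{thm:main}(a).

\section{Noise Restores Positivity}\label{sec:pos}

We now prove Theorem~\ref{thm:pos}. All constants in this section are absolute. We need one classical fact.

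\begin{theorem}[Bourgain~\cite{Bou80}; see {\cite[Chapter 10]{OD14}}]\label{thm:proj}
There is a constant $K\ge1$ such that, on every product probability space, $\|f^{\le D}\|_q\le K^D\|f\|_q$ for all real-valued $f$, all $D\ge1$ and $q\in\{4,8\}$.
\end{theorem}

This extends to matrix-valued $f$: apply it to $\tr(\Xi^\top f)$ for a standard Gaussian matrix $\Xi$, and average the $q$th powers.

Write $f^{(i)}$ for $f$ evaluated after resampling bit $i$. The Dirichlet form is
\[
\cE(f,g)=\sum_S|S|\tr\big(\hat f(S)^\top\hat g(S)\big)=\frac12\sum_i\Ex\tr\big((f-f^{(i)})^\top(g-g^{(i)})\big).
\]

\subsection{Splitting a Noisy Square}

Let $b_j=4(j+1)^22^j$, and let $J$ be the largest integer with $b_J\le D$. Then $2^J=\Omega(D/\log^2D)$. Let $T_0\ge1$ be a sufficiently large constant, and put $s_j=2^{j-J}T_0$ for $0\le j\le J$.

\begin{lemma}\label{lem:split}
If $\Psi$ is an $M\times M$ matrix function with $\Psi^\top\Psi\preceq I$, then
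\[
P_{T_0}(\Psi^\top\Psi)=\sum_{j=0}^JP_{T_0-s_j}u_j+\Phi_0^\top\Phi_0+\mathcal R,
\]
where $\Phi_0$ is a rectangular matrix function of degree at most $D$, and
\[
0\preceq u_j\preceq I,\qquad \Ex\tr u_j\le s_0\ee^{-2^j}\cE(\Psi,\Psi),\qquad \|\mathcal R\|_2\le\ee^{-D}\sqrt M\,\|\Psi\|_2.
\]
\end{lemma}

\begin{proof}
\emph{The decomposition.} For sets of coordinates $Q\subseteq R$, let
\[
\Psi_{R,Q}=\sum_{S:\,S\cap R=Q}\hat\Psi(S)\chi_{S\setminus R}.
\]
By Parseval, averaging $\Psi^\top\Psi$ over the bits in $R$ gives $\sum_{Q\subseteq R}\Psi_{R,Q}^\top\Psi_{R,Q}$.

Give each coordinate an independent exponential clock of rate one, and let $R_j$ contain those that ring by time $s_j$. Then
\begin{equation}\label{eq:parseval}
P_{s_j}(\Psi^\top\Psi)=\Ex_{\rm clocks}\sum_{Q\subseteq R_j}\Psi_{R_j,Q}^\top\Psi_{R_j,Q}.
\end{equation}
Say that a set $S$ \emph{stops at $j$} if $j$ is the first index with $|S\cap R_j|>b_j$. This depends only on $R_0,\dots,R_j$ and $S\cap R_j$. Let $u_j$ be the part of \eqref{eq:parseval} coming from sets $Q$ that stop at $j$. Clearly $0\preceq u_j\preceq I$.

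In \eqref{eq:parseval} at index $J$, group the sets that stop at $j$ by their intersection $Q$ with $R_j$. By Parseval again, each group sums to the average of $\Psi_{R_j,Q}^\top\Psi_{R_j,Q}$ over the bits in $R_J\setminus R_j$. This function ignores the bits in $R_j$, and the clocks are memoryless. These groups therefore contribute $P_{T_0-s_j}u_j$ in total.

The sets that never stop contribute $\Phi^\top\Phi$. Here $\Phi$ stacks the corresponding matrices $\Psi_{R_J,Q}$, each scaled by the square root of the probability of its chain $(R_0,\dots,R_J)$.

\emph{The stopped terms.} We have
\[
\Ex\tr u_j=\sum_S\|\hat\Psi(S)\|_F^2\Pr[S\text{ stops at }j].
\]
By Markov's inequality, $\Pr[|S\cap R_j|>b_j]\le|S|s_j/b_j\le|S|s_0/4$. This suffices for $j=0$.

For $j\ge1$, condition on $|S\cap R_j|=N>b_j$. Then $|S\cap R_{j-1}|$ is binomial with $N$ trials and success probability at least $1/2$. Stopping at $j$ requires it to be at most $b_{j-1}\le N(\frac12-\frac1{2(j+1)})$. By Hoeffding's inequality, this has probability at most $\exp(-N/(2(j+1)^2))\le\ee^{-2^j}$. The bound on $\Ex\tr u_j$ follows.

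\emph{The remainder.} Put $\nu=\|\Psi\|_2^2$, $\Phi_0=\Phi^{\le D}$ and $\Phi_1=\Phi^{>D}$. Suppose that $S$ never stops and $|S\setminus R_J|>D$. Then $|S|>D$, and more than half of $S$ lies outside $R_J$. This has probability at most $2^{|S|}\ee^{-T_0|S|/2}\le\epsilon$, where $\epsilon=(2\ee^{-T_0/2})^D$. Hence $\|\Phi_1\|_2^2\le\epsilon\nu$.

Since $\Phi^\top\Phi\preceq I$ and $\|\Phi\|_2^2\le\nu$, we have $\|\Phi\|_4^4\le M\nu$ and $\|\Phi\|_8^8\le M^3\nu$. H\"older's inequality and Theorem~\ref{thm:proj} give
\[
\|\Phi_1\|_4\le\|\Phi_1\|_2^{1/3}\|\Phi_1\|_8^{2/3}\le\epsilon^{1/6}(2K^D)^{2/3}(M\nu)^{1/4}.
\]
The remainder is $\mathcal R=\Phi^\top\Phi_1+\Phi_1^\top\Phi_0$, so
\[
\|\mathcal R\|_2\le\|\Phi_1\|_4(\|\Phi\|_4+\|\Phi_0\|_4)\le\epsilon^{1/6}(2K^D)^{5/3}\sqrt{M\nu}.
\]
This is at most $\ee^{-D}\sqrt{M\nu}$ once $T_0$ is large enough.
\end{proof}

\subsection{Putting Things Together}

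\begin{proof}[Proof of Theorem~\ref{thm:pos}]
Scale so that $\|A^{\le2D}\|_2=1$, and let $B_t=P_tA^{\le2D}$. If $\deg\Phi_0\le D$, then
\begin{equation}\label{eq:squares}
\langle B_t,\Phi_0^\top\Phi_0\rangle=\langle P_tA,\Phi_0^\top\Phi_0\rangle\ge0.
\end{equation}

Let $h(x)$ equal $0$ for $x\le1$, $(x-1)^2/2$ for $1\le x\le2$, and $x-3/2$ for $x\ge2$. Its derivative is nondecreasing and $1$-Lipschitz, with values in $[0,1]$. Moreover,
\[
x-2\le h(x)\le\min\{|x|,x^2\},\qquad h'(x)^2\le2h(x),\qquad h(x)\le x\,h'(x)^2.
\]
For $y>0$, put $\Theta(t,y)=\Ex\tr h(-B_t/y)$. Then $y^2\Theta(t,y)\le\min\{1,y\sqrt M\}$.

If $0\preceq u\preceq I$, then $-\langle B_t,u\rangle\le2y\,\Ex\tr u+y\,\Theta(t,y)$ for every $y>0$. Optimizing over $y$ gives
\begin{equation}\label{eq:weak}
-\langle B_t,u\rangle\le3\Big(\Ex\tr u\cdot\sup_{y>0}y^2\Theta(t,y)\Big)^{1/2}.
\end{equation}

Set $T_*=T_0+1$ and $\kappa=1/(100s_0)$, so that $\kappa=\Omega(D/\log^2D)$ and $\kappa\le D$. Consider
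\[
\Gamma=\max\big\{\ee^{\kappa(t-T_0)}y^2\Theta(t,y):0\le t\le T_*,\ y>0\big\}.
\]
The maximum is attained, since the expression vanishes for large $y$ and tends to zero uniformly as $y\to0$. We claim that $\Gamma\le M$.

We may assume $\Gamma>1$, so that a maximizer $(t,y)$ has $t>T_0$. Write $\Theta=\Theta(t,y)$, $Y=-B_t/y$ and $\Psi=h'(Y)$. The derivative of the maximized expression in $t$ is nonnegative, which gives
\[
\cE(\Psi,Y)=-\partial_t\Theta\le\kappa\Theta.
\]
Next we use the matrix form of the Stroock--Varopoulos argument. If symmetric matrices $Y,Y'$ have orthonormal eigenpairs $(\lambda_i,v_i)$ and $(\lambda_j',v_j')$, then for any real functions $f,g$,
\[
\tr\big[(f(Y)-f(Y'))(g(Y)-g(Y'))\big]=\sum_{i,j}(v_i^\top v_j')^2\big(f(\lambda_i)-f(\lambda_j')\big)\big(g(\lambda_i)-g(\lambda_j')\big).
\]
As $h'$ is nondecreasing and $1$-Lipschitz, we get $\cE(\Psi,\Psi)\le\cE(\Psi,Y)\le\kappa\Theta$. The properties of $h$ also give
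\[
\Psi^2\preceq I,\qquad\|\Psi\|_2^2\le2\Theta,\qquad y\Theta\le-\langle B_t,\Psi^2\rangle=-\langle B_{t-T_0},P_{T_0}(\Psi^2)\rangle.
\]

By maximality, $\sup_{w>0}w^2\Theta(t-s_j,w)\le\ee^{\kappa s_j}y^2\Theta$, and $\kappa s_j=2^j/100$. Lemma~\ref{lem:split}, \eqref{eq:squares} and \eqref{eq:weak} now yield
\begin{align*}
y\Theta&\le-\sum_j\langle B_{t-s_j},u_j\rangle+\|\mathcal R\|_2\\
&\le3y\Theta\sqrt{\kappa s_0}\sum_{j\ge0}\ee^{-0.495\cdot2^j}+\ee^{-D}\sqrt{2M\Theta}
\ \le\ \tfrac12y\Theta+\ee^{-D}\sqrt{2M\Theta}.
\end{align*}
Hence $y^2\Theta\le8M\ee^{-2D}$, and $\Gamma\le8M\ee^{\kappa-2D}\le M$, as claimed.

It follows that $\sup_yy^2\Theta(T_*,y)\le M\ee^{-\kappa}$. In \eqref{eq:weak}, take $u$ to be the projection onto the negative eigenspace of $B_{T_*}$. This gives $\Ex\tr(B_{T_*})_-\le3M\ee^{-\kappa/2}$. Further noise cannot increase the left-hand side, by convexity.
\end{proof}

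\section{The Matching Refutation}\label{sec:upper}

We turn to Theorem~\ref{thm:main}(b). Since $\sigma>\theta(\delta)$, we can choose new constants $0<\delta'<\delta$ and $\lambda',\lambda$ with
\[
\frac a{1-\delta'}<\lambda'<\lambda<\min\Big\{c-1,\frac\sigma{\beta-\delta'}\Big\}.
\]
Let $t=\lceil n^{\delta'}\rceil$, $\gamma=c-1-\lambda$ and $\gamma'=c-1-\lambda'>\gamma$. By Lemma~\ref{lem:sparse}, we may assume that $G$ is $(t\log n,\gamma')$-sparse.

Let $\pE$ satisfy \eqref{eq:size} and \eqref{eq:deg}, and put $m_*=\pE\sum_{e\in E}z_e$. All polynomials below have degree $O(t)=o(r)$. Monomials are squares, so we may multiply constraints by them.

\subsection{The Witness Tree}

A \emph{gluing} takes several disjoint copies of a hypertree and identifies the copies of one vertex.

\begin{lemma}\label{lem:tree}
For arbitrarily large $d$, repeated gluing from one hyperedge gives a hypertree $\cT$ with $d$ hyperedges and the following property. Its vertices can be labeled \emph{pinned} or \emph{free} so that at most $\lambda d+2$ are pinned, and every set $Y$ of free vertices meets at least $|Y|/\gamma$ hyperedges.
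\end{lemma}

\begin{proof}
We maintain two pinned vertices $u,u'$ and a surplus $s\in(0,1]$. The invariant is that, for every split $s=s_1+s_2$ into nonnegative parts, each hyperedge can distribute $\gamma$ units among its vertices so that every free vertex gets $1$, $u$ gets $s_1$, $u'$ gets $s_2$, and the rest get nothing.

Start with one hyperedge that has $\lceil\gamma\rceil-1\le c-2$ free vertices, and $s=\gamma-\lceil\gamma\rceil+1$.

In each step, glue $j=\lfloor1/s\rfloor+1\ge2$ copies at $u$, and make $u$ free. The new surplus is $js-1\in(0,s]$. The new distinguished vertices are the first two copies of $u'$. Given a split $s_1+s_2$ of the new surplus, copy $i\in\{1,2\}$ sends $s_i$ to its $u'$ and $s-s_i$ to $u$. The other copies send $s$ to $u$, which receives exactly $1$.

The invariant gives the claim about $Y$. It also shows that $\gamma d-s$ of the $(c-1)d+1$ vertices are free.
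\end{proof}

Fix such a tree, with $d$ a large constant, and let $\ell$ be the number of pinned vertices. A \emph{homomorphism} $\varphi:V(\cT)\to V$ maps each hyperedge onto a hyperedge of $G$. Put $z_\varphi=\prod_{f\in\cT}z_{\varphi(f)}$. Call $\varphi$ \emph{proper} if distinct hyperedges have distinct images, and let $W$ be the sum of $z_\varphi$ over proper $\varphi$.

\subsection{Counting the Witnesses}

\begin{lemma}\label{lem:many}
$\pE W\ge k(m_*/k)^d-O(k\Delta^{d-1})$.
\end{lemma}

\begin{proof}
If $g$ is a nonnegative combination of monomials and $\tau\ge0$, then
\begin{equation}\label{eq:jensen}
g^j-j\tau^{j-1}g+(j-1)\tau^j=(g-\tau)^2\sum_{i=0}^{j-2}(i+1)\tau^ig^{j-2-i}
\end{equation}
is a sum of squares.

Consider a gluing of $j$ copies at $u$. Let $g_v$ be the sum of $z_\varphi$ over homomorphisms of one copy with $\varphi(u)=v$. The sum over homomorphisms of the glued tree is $\sum_vg_v^j$. Multiply \eqref{eq:jensen} for $g_v$ by $x_v$, sum over $v$, and take $\tau=\frac1k\pE\sum_vg_v$. Since $x_vg_v=g_v$, this gives $\frac1k\pE\sum_vg_v^j\ge\tau^j$. By induction, the sum over all homomorphisms of $\cT$ has pseudo-expectation at least $k(m_*/k)^d$.

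To bound the improper ones, root $\cT$ and order its hyperedges outward from the root. Fix a pair with the same image, and sum out the hyperedges in reverse order. The later member of the pair has $O(1)$ placements. Every other hyperedge costs a factor $O(\Delta)$ by \eqref{eq:deg}, and the root costs $k$ by \eqref{eq:size}.
\end{proof}

\begin{lemma}\label{lem:few}
$\pE W\le O\big(t\Delta^d+t(k/t)^\ell\big)$.
\end{lemma}

\begin{proof}
Let $S$ be a set of at most $\ell t$ vertices. Let $F_S$ be the union of the edge images of all proper homomorphisms whose pinned vertices land in $S$. We claim that $|F_S|\le|S|/(\gamma'-\gamma)$.

Build the union $F$ one image at a time. New vertices outside $S$ have only free preimages. By Lemma~\ref{lem:tree}, any $y$ such vertices bring at least $y/\gamma$ new hyperedges. So $F$ always spans at most $|S|+\gamma|F|$ vertices. Sparsity gives the claimed bound as long as $|F|\le t\log n$. Each step adds at most $d$ hyperedges, so $F$ never leaves this range.

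For $i\le t$, let $Z_i$ be the sum of $z_{\varphi_1}\cdots z_{\varphi_i}$ over ordered tuples of proper homomorphisms with vertex-disjoint images. Suppose the pinned vertices of a tuple have image $S$. Then its $i$ images are the components of a subset of $F_S$. There are thus at most $2^{O(i)}i!$ such tuples, and each monomial has pseudo-expectation at most $\pE x_S$. Iterating \eqref{eq:size} gives $\sum_{|S|=j}\pE x_S\le k^j/j!$. Hence
\[
\pE Z_i\le2^{O(i)}\,i!\sum_{j\le\ell i}\frac{k^j}{j!}\le2^{O(t)}\big(t(k/t)^\ell\big)^i.
\]

A tuple covers $O(t)$ vertices. By \eqref{eq:deg}, summing over the homomorphisms that touch a given vertex costs a factor $O(\Delta^d)$. So for some $b=O(t\Delta^d)$ and all $i+j<t$,
\[
\pE[Z_iW^{j+1}]\le\pE[Z_{i+1}W^j]+b\,\pE[Z_iW^j].
\]
Starting from $Z_0=1$, we obtain
\[
\pE W^t\le\sum_i\binom tib^{t-i}\,\pE Z_i\le2^{O(t)}\big(b+t(k/t)^\ell\big)^t.
\]
Finally, $(\pE W)^t\le\pE W^t$ by \eqref{eq:jensen}.
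\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b) and (c)]
The two lemmas give
\[
\Big(\frac{m_*}{k\Delta}\Big)^d\le O\bigg(\frac1\Delta+\frac tk+\frac kt\Big(\frac{(k/t)^\lambda}{\Delta}\Big)^d\bigg).
\]
Since $\lambda(\beta-\delta')<\sigma$, this is $n^{-\Omega(1)}$ for large $d$. This proves (b).

For (c), let $A$ be the adjacency matrix. The matrix Bernstein inequality gives the standard bound $\|A-p\ind\ind^\top\|_{\rm op}\le n^{a/2+o(1)}$ w.h.p. Therefore
\[
2m_*\le\pE[x^\top Ax]\le pk^2+n^{a/2+o(1)}k,
\]
which is the upper bound.

If $\sigma<\beta-\alpha$, an integral solution exists w.h.p.: fix $k$ vertices and keep each edge among them with probability $\Delta/(2kp)$. If $\beta-\alpha\le\sigma<a/2$, then $\delta_1=2\beta-1$ satisfies $\delta<\delta_1<\min\{\beta,\alpha\}$ and $\theta(\delta_1)=a/2$. Apply (a) with $\delta_1$.
\end{proof}

\section{A Sherali-Adams Solution for Every $k$}\label{sec:sa}

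Write $y_{S,T}=\sum_{J\subseteq T}(-1)^{|J|}y_{S\cup J}$.

\begin{theorem}\label{thm:sa}
Let $0<\beta<1$ and $0<\delta<\min\{\beta,a,\alpha/(6c)\}$. W.h.p.\ there is $\{y_S\}_{|S|\le r+c}$ with $y_\emptyset=1$ such that, whenever $|S|+|T|\le r$,
\begin{gather*}
0\le y_{S,T}\le1,\qquad\sum_{i\in V}y_{S\cup\{i\},T}\le k\,y_{S,T},\qquad\sum_{e\in E}y_{S\cup e,T}\ge\frac{k^{c-\alpha}}{r^{8c}}\,y_{S,T},\\
\sum_{e\in E:\,e\ni v}y_{S\cup e,T}\ge\frac{k^{c-1-\alpha}}{r^{8c}}\,y_{S,T}\qquad(v\in S).
\end{gather*}
\end{theorem}

We keep the form of the solution in~\cite{CM18}, with the dampening factor of~\cite{BCVGZ12}. The new step is a second closure, which reduces the size constraint to extensions of constant size.

\paragraph{The Solution.}
For $j=1,2,3$, let $\gamma_j=\alpha-2jc\delta$ and $\psi_j(W)=|W|-\gamma_j|E(W)|$. By Lemma~\ref{lem:sparse}, $G$ is w.h.p.\ $(r\log^2n,\gamma_1)$-sparse. For $|W|\le r\log n$, this implies $|E(W)|\le|W|/\gamma_1$. Hence $\psi_2(W)$ and $\psi_3(W)$ are $\Omega(|W|)$.

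All minima below are over sets of size at most $r\log n$. If $|S|\le r+c$, a minimizer of $\psi_2$ or $\psi_3$ among supersets of $S$ has size $O(r)$, so the cutoff is never binding. Define
\[
f(S)=\min_{W\supseteq S}\psi_3(W),\qquad y_S=(2r)^{-|S|}n^{-(1-\beta)f(S)}.
\]
Then $y_\emptyset=1$, and $y_{S\cup\{i\}}\le y_S/(2r)$ for $i\notin S$. For disjoint $S,T$ with $|T|\le r$, it follows that $|y_{S,T}-y_S|\le(\sqrt\ee-1)y_S$, and so
\begin{equation}\label{eq:damp}
y_S/3\le y_{S,T}\le2y_S.
\end{equation}
If $S$ meets $T$, then $y_{S,T}=0$. The values $y_{S,T}$ over the ordered partitions of a fixed set sum to $1$, so each is at most $1$.

\subsection{Proof of the Density and Degree Constraints}

Add $e\in E$ to a minimizer for $S$. This shows that $f(S\cup e)-f(S)$ is at most $c-\gamma_3$, and at most $c-1-\gamma_3$ if $e$ meets $S$.

W.h.p.\ all degrees are $\Theta(n^a)$, and every pair of vertices lies in $O(n^{a-1}+\log n)$ hyperedges. As $\delta<\min\{a,1\}$, each $v\notin T$ lies in $\Omega(n^a)$ hyperedges that avoid $T$. There are $\Omega(n^{1+a})$ such hyperedges in total. Summing over them and using \eqref{eq:damp} gives the factors $\Omega(k^{c-1-\alpha}r^{-7c})$ and $\Omega(k^{c-\alpha}r^{-7c})$, which suffice.

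\subsection{Proof of the Size Constraint}

We use an extension bound in the style of Spencer~\cite{Spe90}. A \emph{pattern} is a hypergraph of bounded size on a set of roots and a further set $Y$, in which every hyperedge meets $Y$. For $Y'\subseteq Y$, let $e(Y')$ count the hyperedges whose non-root vertices all lie in $Y'$. W.h.p., every placement of the roots extends to at most $n^{\delta/2}B$ copies in $G$, where
\[
B=\max_{Y'\subseteq Y}n^{|Y\setminus Y'|-\alpha(e(Y)-e(Y'))}.
\]
To see this, expand the $j$th moment of the count, one copy at a time. If exactly $Y'$ lands on vertices already used, the copy has $O_j(n^{|Y\setminus Y'|})$ placements and needs at least $e(Y)-e(Y')$ new hyperedges. So the moment is $O_j(B^j)$. Markov's inequality for a large constant $j$ allows a union bound over patterns and roots.

Now fix $S$, and let $W\supseteq S$ minimize $\psi_2$. The vertices of $W$ contribute $O(r)y_S=o(k)y_S$ to $\sum_iy_{S\cup\{i\}}$.

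For $i\notin W$, let $W_i$ attain $f(S\cup\{i\})$. Consider the pattern with $Y=W_i\setminus W$ and hyperedges $E(W\cup Y)\setminus E(W)$, rooted at their vertices in $W$. Put $w=|Y|-\gamma_3e(Y)$. Then
\[
w\le\psi_3(W_i)-\psi_3(W_i\cap W)\le f(S\cup\{i\})-f(S)\le1.
\]
Minimality of $W$ gives $|Y'|\ge\gamma_2e(Y')$ for all $Y'\subseteq Y$. Taking $Y'=Y$ shows that $e(Y)\le1/(2c\delta)$, so the pattern has bounded size. Moreover,
\[
|Y\setminus Y'|-\alpha\big(e(Y)-e(Y')\big)\le|Y|-\gamma_2e(Y)=w-2c\delta\,e(Y).
\]
The roots have $O(n^{c\delta e(Y)})$ placements in $W$. So each pattern accounts for $O(n^{w+\delta/2})$ vertices $i$, and each of these has $y_{S\cup\{i\}}\le n^{-\delta-(1-\beta)w}y_S$. Their total is $O(n^{\beta w-\delta/2})y_S=o(k)y_S$.

There are $O(1)$ patterns, so \eqref{eq:damp} completes the proof of Theorem~\ref{thm:sa}.

\section{The Integrality Gaps}\label{sec:gaps}

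\subsection{Sum-of-Squares}

\begin{proof}[Proof of Corollary~\ref{cor:gaps}]
Let $N=n^{1-\delta}$, and write $n^\beta=n^\delta N^{\beta'}$ and $n^a=N^{a'}$. Theorem~\ref{thm:main}(a) applies whenever $0<\beta'\le1/2$ and $0<a'<c-1$. It allows $\Delta=\lceil N^{a'\beta'}n^{-\varepsilon'}\rceil$ for any small $\varepsilon'>0$.

By Chernoff and union bounds, w.h.p.\ any $s$ vertices span $O(s\log n+s^cp)$ hyperedges. This is $O(s\log n)$ for $s\le s_*=n^\delta N^{1-a'/(c-1)}$. So the D$k$SH gap is $\Omega(\Delta/\log n)$ if $k\le s_*$. The M$p$U gap, with $m$ hyperedges required, is $\Omega(\Delta/\log n)$ if $m\le s_*$.

For D$k$SH, take $\beta'=1/2$ and $a'=(c-1)/2$. Then $k\le s_*$.

For M$p$U, take $\beta'=1/(\sqrt c+1)$ and $a'=\sqrt c-1$. Then $\beta'(1+a')=1-a'/(c-1)$, so $m\le s_*$.

For SSBVE, use the incidence graph of $G$, whose variables are the $z_e$ for $e\in E$ and the $x_v$. Take $\beta'=1/2$ and $a'=(c-1)/(c+1)$, so that again $m\le s_*$. Here $|L|=\Theta(rN^{1+a'})$, and $N^{a'\beta'}$ has order $(|L|/r)^{(c-1)/(4c)}$. Let $c$ be a large constant. As $\delta$ ranges over $(0,1)$, so does the limit of $\log_{|L|}r$.
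\end{proof}

\subsection{General Semidefinite Relaxations}

As in~\cite{LRS15}, a relaxation of size $M$ consists of an affine slice $\mathcal K$ of the $M\times M$ PSD cone, points $Q_S\in\mathcal K$ for $|S|\le k$, and affine objectives $w_G$ with $w_G(Q_S)=|E(S)|$. Only $w_G$ depends on $G$.

\begin{proof}[Proof of Corollary~\ref{cor:sdp}]
Use the D$k$SH parameters above. It suffices to show that w.h.p.\ $\sup_{\mathcal K}w_G>m$.

Restrict to the smallest face of the cone containing $\mathcal K$, so that strong duality holds. Append a diagonal entry $1$ to each $Q_S$. If $\sup_{\mathcal K}w_G\le m$, duality gives $U_G\succeq0$ with
\[
m-|E(S)|=\tr(U_GQ_S)\qquad\text{for all }|S|\le k.
\]

We rescale in the spirit of~\cite{BDP15}. Restrict to the span of the ranges of the $Q_S$, and let $\Sigma$ maximize the determinant over their convex hull. After a change of basis independent of $G$, we have $\Sigma=I$. First-order optimality gives $\tr Q_S\le M+1$. Also $\tr U_G=\tr(U_G\Sigma)\le m$.

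Apply Corollary~\ref{cor:fixed} to $Q_{\omega\cap V}$. W.h.p., if $U_G$ exists, then $\sum_{e\in E}\Lambda[x_e]$ is at most $m\Lambda[1]$ plus a negligible term. On the other hand, $\Lambda[x_e]\ge\Lambda[z_e]$. The entry of $Z$ indexed by the empty configuration then shows, by Lemma~\ref{lem:density}, that the sum is at least $2m\Lambda[1]$ minus a negligible term. This contradicts Lemma~\ref{lem:normal}.
\end{proof}

\section{Discussions and Open Questions}\label{sec:open}

Theorem~\ref{thm:main} determines the SoS level throughout the range of the Planted Dense Subgraph Conjecture. It leaves the following questions open.
\begin{enumerate}
\item For $c\ge3$ and $k>\sqrt{nr}$, part (b) still holds, but we have not determined the threshold. We expect spectral tensor certificates to matter there.
\item The refutation in part (b) uses the degree bound \eqref{eq:deg}. Our lower bounds survive its removal, but the weaker relaxation may need even more levels.
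\item We obtain lifted minimum degree constraints only for Sherali-Adams, and do not claim that the loss $r^{8c}$ is optimal. What is the exact tradeoff for that relaxation?
\item Is $(n/r)^{1/4}$ the worst-case gap for D$k$S at level $r$, or are there harder instances than random graphs?
\end{enumerate}

\end{document}
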